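\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{coro}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}

\def\R{{\mathbb R}}
\def\T{{\mathbb T}}
\def\d{\,{\rm d}}
\def\la{\langle}
\def\ra{\rangle}
\allowdisplaybreaks
\numberwithin{equation}{section}

\title[Open-loop stabilization for Vlasov--Poisson]{Open-Loop Stabilization for All Time
of Unstable Vlasov--Poisson Equilibria}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The known controls that suppress kinetic plasma instabilities for all time either
measure the plasma or require its exact initial state. We show that neither is necessary
for the one-dimensional Vlasov--Poisson system. For every compactly supported homogeneous
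equilibrium of sufficiently high Gevrey regularity, however unstable, we construct one smooth
external electric field which keeps all solutions with nearby Gevrey data within a prescribed
$L^1$ distance of the equilibrium for all time. After a finite time the field is a travelling
wave, and the solutions converge to travelling waves by nonlinear Landau damping.
\end{abstract}

\maketitle

\section{Introduction}

A rapidly oscillating force can stabilize an unstable equilibrium without any measurement of
the state. The classical example is the inverted pendulum, which is explained by the averaging
method \cite{BM}. Physicists have long tried to treat plasmas in the same way, see e.g. the
linear theories \cite{AS,QD} of two components in oscillating relative motion. The basic kinetic
model for the question is
\begin{equation}\label{VP}
\partial_tf+v\partial_xf+(E[f]+H)\partial_vf=0,\qquad
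\partial_xE[f]=\iota\Big(\rho-\frac1{2\pi}\int_\T\rho\d x\Big).
\end{equation}
Here $x\in\T=\R/2\pi\mathbb Z$, $v\in\R$, $\rho=\int f\d v$, the field $E[f]$ has mean zero,
and $H(t,x)$ is an external field. The sign is $\iota=1$ for a plasma and $\iota=-1$ for
gravitation. When $H=0$ every $\mu(v)$ is an equilibrium, and two-stream and bump-on-tail
profiles can be unstable \cite{Pe,GS}.

Several recent works seek an $H$ that suppresses these instabilities. Optimized static fields
delay them in numerical experiments, but only for a finite time \cite{ELWY,GLYZ}. Einkemmer, Li,
Mouhot and Yue \cite{ELMY} suppress them for all time, with a field computed from the exact
initial perturbation. Feedback laws are developed in \cite{LWC,XLM,YH}. They need observations
on the time scale of the instability, which are hard to obtain \cite{ELMY,GLYZ}. As far as we
know, it has remained open whether one field, fixed in advance, can suppress the instability for
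all time when the perturbation is unknown.

In this paper we answer this question affirmatively for compactly supported equilibria in
Gevrey classes close to the analytic one. No spectral condition, symmetry or smallness is
required of the equilibrium.

Specifically, given $\mu$ and $\varepsilon>0$, we construct a smooth bounded field $H$ of mean
zero which equals a travelling wave $H_\infty(x+ct)$ after a finite time. Every solution that
starts close enough to $\mu$ satisfies $\sup_{t\ge0}\|f(t)-\mu\|_{L^1}\le\varepsilon$, and its
electric field converges to a travelling wave (Theorem \ref{main}). There is also a purely
time-periodic field with an asymptotically stable periodic solution $\varepsilon$-close to $\mu$
(Corollary \ref{periodic}). The wave is a narrow, fast potential barrier which all particles
pass. The delay it causes depends strongly on the velocity, so that on average the particles
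behave as if they were very light, and phase mixing prevails over their interaction.

Some ingredients have a history. That a wave changes the effective mass is known in physics
\cite{ZDF}. Stabilization by a spread of revolution frequencies \cite{KS} and the use of position
as the independent variable are standard in accelerator theory. Like \cite{ELMY}, we let $H$
cancel the field of one reference solution. The main work is the passage from finite to infinite
time intervals, which requires nonlinear Landau damping near a strongly inhomogeneous state.
The theorems of \cite{MV,BMM,GNR} concern homogeneous states; for inhomogeneous ones see e.g. the
linear theory \cite{We} and the large time analysis of the HMF model \cite{FRS}. We prove the
result we need in full. Estimates along characteristics with a shrinking radius of regularity
come from \cite{MV}, and generating functions are used in \cite{GNR}. Our norms measure the
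regularity of the field in time only.

Section 2 contains the facts we need on Gevrey solutions, majorant series and passing orbits.
Sections 3 and 4 prove damping for the linear and the nonlinear equation respectively. In
Section 5 we construct the wave by averaging and prove the stabilization theorem.

\section{Preliminaries}

\subsection{Gevrey solutions on finite intervals}

Let $\Gamma$ be the periodic function equal to $\frac12-\frac{x}{2\pi}$ on $(0,2\pi)$. We call
$\iota\Gamma*\rho$ the \emph{field of} $\rho$. Thus $E[f]=\iota\Gamma*\rho$ and
$\|E[f]\|_\infty\le\frac12\|f\|_{L^1}$. For a solution of the linear equation
\begin{equation}\label{lin}
\partial_tf+v\partial_xf+\Phi(t,x)\partial_vf=0
\end{equation}
with any force $\Phi$, the continuity equation gives
\begin{equation}\label{amp}
\partial_tE[f]=-\iota\Big(J-\frac1{2\pi}\int_\T J\d x\Big),\qquad J:=\int vf\d v.
\end{equation}

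\begin{definition}
Let $a>1$. A function $h$ belongs to $G^a$ \emph{with bound} $B$ if
$|\partial^\nu h|\le B^{|\nu|+1}|\nu|!^a$ for all multi-indices $\nu$. On an unbounded time
interval, $G^a$ means $G^a$ on each bounded subinterval.
\end{definition}

\begin{lemma}\label{local}
Let $H\in G^a([0,t_*]\times\T)$. For data with a common compact support and a common $G^a$
bound, the solutions of \eqref{VP} have a common compact support and a common $G^a$ bound on
$[0,t_*]\times\T\times\R$. They depend continuously on the data in the uniform norm, and are
unique among compactly supported Lipschitz solutions. The same holds for \eqref{lin} with
$\Phi\in G^a$.
\end{lemma}

\begin{proof}
The field is bounded by the conserved $L^1$ norm, so the support and the density stay bounded.
Existence of smooth solutions, uniqueness and continuous dependence follow by the usual
iteration and Gronwall argument.

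Put $b_n(t)=\max_{|\nu|=n}\|\partial^\nu_{x,v}f(t)\|_\infty$ and $m_n=n!^a/(n+1)^2$, so that
$\sum_i\binom ni m_im_{n-i}\le Cm_n$. Differentiating the equation gives
\[
b_n(t)\le b_n(0)+\int_0^t\Big(Cnb_n+\sum_{j=2}^n\binom nj(Cb_{j-1}+C^jj!^a)\,b_{n-j+1}\Big).
\]
Since $\binom nj\le n\binom n{j-1}$, induction yields $b_n\le m_n(R_0e^{\gamma t})^n$ for
$n\ge1$, if $R_0$ and $\gamma$ are large. Now apply $\partial_t^k\partial^\nu_{x,v}$ to
$\partial_tf=-v\partial_xf-(E+H)\partial_vf$. The same convolution inequality and induction on
$k$ give $|\partial_t^k\partial_{x,v}^\nu f|\le Cm_{k+|\nu|}R_1^{k+|\nu|}R_2^k$ for large
$R_1,R_2$.
\end{proof}

\subsection{Majorant series}

Fix $s>1$. For a smooth germ $h$ at $0\in\R^p$ and a vector $Z$ of positive radii, put
\[
[h]=[h](Z):=\sum_\nu\frac{|\partial^\nu h(0)|}{\nu!\,|\nu|!^{s-1}}Z^\nu,\qquad
\la h\ra:=[h]-|h(0)|.
\]
For germs $h_1,\dots,h_m$ and a smooth function $Q$ we have
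\begin{equation}\label{comp}
[h_1h_2]\le[h_1][h_2],\qquad
[Q(h_1,\dots,h_m)]\le\sum_\nu\frac{|\partial^\nu Q(h(0))|}{\nu!\,|\nu|!^{s-1}}
\prod_i\la h_i\ra^{\nu_i}.
\end{equation}
To see this, multiply or substitute the Taylor series and use
$k!\,n_1!\cdots n_k!\le(n_1+\dots+n_k)!$ for $n_i\ge1$. The inequalities remain true when all
series are truncated at the same total order. In particular, if
$|\partial^\nu Q|\le Cr^{-|\nu|}|\nu|!^s$ and $\sum\la h_i\ra\le r/2$, then $[Q(h)]\le2C$.

\subsection{Passing orbits}

Let $V\in C^1(\T)$ and let $I$ be a compact interval with $\min I>\max V$. In the region $v>0$
we replace $v$ by the energy $e=v^2/2+V(x)\in I$, and write
\begin{gather*}
v(x,e)=\sqrt{2(e-V(x))},\qquad \tau(y,x,e)=\int_y^x\frac{\d x'}{v(x',e)},\qquad
T(e)=\tau(0,2\pi,e),\\
\Omega=2\pi/T,\qquad \theta(x,e)=\Omega(e)\tau(0,x,e),\qquad
\varphi(t,x,e)=\theta(x,e)-\Omega(e)t .
\end{gather*}
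These functions are holomorphic in $e$ near $I$, $\Omega'>0$, and $\theta_e$ is periodic in $x$.
For $\ell=x-y>0$, the functions $\tau/\ell$ and $\tau_e/\ell$ and their reciprocals are bounded
on a fixed complex neighborhood of $I$. All these bounds persist under uniformly small changes
of $V$.

For a force $-V'+D(t,x)$, the characteristics and moments are
\[
\frac{{\rm d}t}{{\rm d}x}=\frac1{v(x,e)},\qquad \frac{{\rm d}e}{{\rm d}x}=D(t,x),\qquad
\rho=\int\frac fv\d e,\qquad J=\int f\d e.
\]
When $D=0$ a solution has the form $g(\varphi,e)$, with $g(\vartheta,e)$ $2\pi$-periodic in
$\vartheta$. We call $g$ its \emph{profile}, and the average of $g$ over $\vartheta$ its
\emph{mean profile}.

Fix $\sigma_*$ with
\begin{equation}\label{sig}
\sigma_*\min\Omega'>2\max|\theta_e|.
\end{equation}
For $\sigma\ge\sigma_*$ the function $\Psi=\Omega(e)+(\theta(y,e)-\theta(x',e))/\sigma$ has
$\Psi_e>0$. Put $\mathcal Dh=\partial_e(h/\Psi_e)$. For smooth $F$ supported in the interior of
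$I$ define
\[
N(V,F):=2\pi\Big(\sigma_*\|F'\|_{L^1}+\frac1{\sigma_*}\sup_{\sigma\ge\sigma_*,\,y}
\int_\T\int_I\big|\mathcal D^2\big(F'\theta_x(x',\cdot)\big)\big|\d e\d x'\Big).
\]
This quantity is continuous in $(V,F)\in C^0\times C^3$.

\begin{lemma}\label{kernel}
There is a kernel $K_F$, linear in $F$, with the following properties. Let $\psi$ and $D$ be
bounded and continuous, with $D(t,\cdot)$ of mean zero and $D=0$ for $t\le0$. Then the field of
\begin{equation}\label{resp}
-\int_{-\infty}^x\int_I\psi(\tau)D(t-\tau,y)\frac{F'(e)}{v(x,e)}\d e\d y,\qquad\tau=\tau(y,x,e),
\end{equation}
is $\int_0^\infty\int_\T\psi(\sigma)K_F(\sigma,x,y)D(t-\sigma,y)\d y\d\sigma$. Moreover, for
$k\ge2$,
\[
2\pi\int_0^\infty\sup_{x,y}|K_F|\d\sigma\le N(V,F),\qquad
|K_F|\le C_k\sigma^{-k}\|F\|_{C^{k+1}}\quad(\sigma\ge\sigma_*).
\]
\end{lemma}

\begin{proof}
Evaluate \eqref{resp} at $x'$ and integrate against $\iota\Gamma(x-x')$. By periodicity we may
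integrate over $y\in\T$, $x'>y$. Substitute $\sigma=\tau(y,x',e)$, with inverse
$x'=X(\sigma,y,e)$. This gives the formula with
\[
K_F=-\iota\int_I\big(\Gamma(x-X(\sigma,y,e))-\bar\Gamma(x,e)\big)F'(e)\d e .
\]
Here $\bar\Gamma$ is the average of $\Gamma(x-\cdot)$ in the angle $\theta$, which may be
subtracted because $D$ has mean zero. Hence $|K_F|\le\|F'\|_{L^1}$.

The point $X$ has angle $\theta(y,e)+\Omega\sigma$. The Fourier series of $\Gamma(x-\cdot)$ in
the angle converges boundedly off the jump, so for $\sigma\ge\sigma_*$
\[
K_F=-\frac\iota{2\pi}\sum_{m\ne0}\int_\T\Gamma(x-x')\int_IF'\,\theta_x(x',e)
\exp(im\sigma\Psi)\d e\d x'.
\]
Integrating by parts $k$ times in $e$ gives the second bound. For $k=2$ the numerical factor is
$\frac1{4\pi}\sum_{m\neq0}m^{-2}<1$, which gives the first.
\end{proof}

\section{Damping for linear equations}

Fix an integer $A\ge13$ and $\alpha\in(0,1)$, and let
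\begin{equation}\label{par}
\kappa=\frac\alpha{100},\qquad s=1+\frac{\kappa}{4(A+1)},\qquad 1<a<s.
\end{equation}
We work near a reference solution $f^0$ of \eqref{lin}, under these conditions:
\begin{enumerate}
\item[\textbf{(H1)}] $\Phi\in G^a([0,\infty)\times\T)$ has mean zero in $x$, and $\Phi=-U'(x)$
for $t\ge1$. The datum $f^0(0)$ is in $G^a$ and is supported in a compact set $S$.
\item[\textbf{(H2)}] The flow of \eqref{lin} from time $0$ to time $1$ maps $S$ into
$\{v>0,\ v^2/2+U\in\operatorname{int}I\}$, where $\min I>\max U$.
\item[\textbf{(H3)}] For $V=U$ we have $T/(|T'|v^2)>\alpha$ on $\T\times I$.
\item[\textbf{(H4)}] $N(U,F^0)<1/10$ for some $\sigma_*$ satisfying \eqref{sig}, where $F^0$ is
the mean profile of $f^0$ for $t\ge1$.
\end{enumerate}
Fix $\chi\in G^a(\R)$ with $0\le\chi\le1$, $\chi=1$ on $(-\infty,1]$ and $\chi=0$ on
$[2,\infty)$. For $t\ge1$ put
\[
\|D\|_t:=\sup_x\sum_{n\ge0}|\partial_t^nD(t,x)|\frac{t^{\kappa n}}{n!^s}.
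\]

Let $t_0$ be large. For a datum $f_{\rm in}\in G^a$ supported in $S$, let $\hat f$ solve
\eqref{VP} with external field $\Phi-E[f^0]$, and put $\hat D=E[\hat f]-E[f^0]$. Note that $f^0$
solves the same equation.

\begin{definition}\label{close}
The datum is \emph{$t_0$-close} if
\begin{enumerate}
\item $[\hat f-f^0](t_0,t_0,t_0)\le1/t_0$ at every point of $[0,t_0]\times\T\times\R$;
\item $|\hat D|+|\partial_x\hat D|\le t_0^{-A}$ on $[0,2t_0]\times\T$;
\item $\|\chi(\cdot/t_0)\hat D\|_t\le(2t_0)^{-A}$ for $1\le t\le2t_0$.
\end{enumerate}
\end{definition}

\begin{remark}\label{delta}
For every $B$ and $t_0$ there is $\delta>0$ such that data with $G^a$ bound $B$ and
$\|f_{\rm in}-f^0(0)\|_\infty\le\delta$ are $t_0$-close. Indeed, by Lemma \ref{local} and
interpolation each derivative of $\hat f-f^0$ tends to zero with $\delta$. The series are
dominated because $a<s$.
\end{remark}

Fix a $t_0$-close datum and a number $L\ge1$. Let $\mathcal X$ be the set of continuous fields
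$D$ on $[0,\infty)\times\T$ which are smooth in $t$, have mean zero and are $L$-Lipschitz in $x$,
and satisfy
\[
D=\hat D\quad(t\le t_0),\qquad \|D-D_\infty\|_t\le t^{-A}\quad(t\ge t_0)
\]
for some $D_\infty(x)$. For $D\in\mathcal X$ let $f^D$ solve \eqref{lin} with force $\Phi+D$ and
datum $f_{\rm in}$. Put
\[
V(x)=U(x)-\int_0^xD_\infty,\qquad \tilde D=D-D_\infty .
\]
After time $1$ the force is $-V'+\tilde D$, and we use the notation of Section 2.3 for this $V$.
We have $|D_\infty|\le2t_0^{-A}$ and
\begin{equation}\label{Dt}
\|\tilde D\|_u\le3\max(u,t_0)^{-A}\qquad(u\ge1).
\end{equation}

We estimate $E[f^D]$ at a fixed time $t\ge t_0$, and write $u$ for the running time. Choose
$t_1\in[t^{3/4},2t^{3/4}]$ and put $r=t^{-4/5}$. Constants $C$ do not depend on
$t_0,t,t_1,f_{\rm in},L$ or $D$. The symbol $o(1)$ refers to $t_0\to\infty$ and is uniform in the
other quantities.

For $\lambda=(\lambda_1,\lambda_2)$ near $[0,1]^2$ put $D^+=(1-\chi(u/t_1))\tilde D$ and
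\[
D_\lambda=\chi(2u/t_1)\tilde D+\lambda_1\big(\chi(u/t_1)-\chi(2u/t_1)\big)\tilde D+\lambda_2D^+ .
\]
Let $f_\lambda$ be the solution with force $-V'+D_\lambda$ that equals $\hat f$ at time $1$, and
let $\rho_\lambda$ be its density. Then $f_{11}=f^D$, and $f_\lambda=\hat f$ for
$1\le u\le\min(t_0,t_1/2)$. By \eqref{Dt} the energy of a particle changes by $o(1)$ in total.
So all $f_\lambda$ are supported where $v>0$ and $e\in I'$, for a fixed compact
$I'\subset\operatorname{int}I$.

We differentiate in the direction $(t+z,e+z\beta(e))$, where $\beta=T/(tT')$. For $h$ supported
in $e\in I'$ and small $z$,
\begin{equation}\label{shift}
\int h(t+z,e)\d e=\int h(t+z,e+z\beta(e))\,(1+z\beta'(e))\d e.
\end{equation}

\begin{lemma}\label{free}
Let $Z\le t^{1/2}$, $y\le x$ and $t':=t-\tau(y,x,e)\ge1$. If $t_0$ is large, then
\begin{align*}
\la t+z-\tau(y,x,e+z\beta)\ra(Z)&\le Z(t'/t)^{2\kappa},\\
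\la\varphi(t+z,x,e+z\beta)\ra(Z)&\le C(Z+Z^2)/t .
\end{align*}
\end{lemma}

\begin{proof}
By Cauchy's estimates the first expression is at most $Z(|1-\beta\tau_e|+C\tau Z/t^2)$. Now
$t\beta\tau_e=(T/|T'|)\int_y^xv^{-3}$. This is at least $\alpha\tau$ by (H3). It equals
$\tau+O(1)$, because it agrees with $\tau$ over full periods.

If $t'\ge t/2$, the factor multiplying $Z$ is therefore at most
\[
1-(\alpha-o(1))\tau/t\le1-4\kappa\tau/t\le(t'/t)^{2\kappa}.
\]
If $1\le t'<t/2$, it is at most
$t'/t+Ct^{-1/2}\le(2^{2\kappa-1}+o(1))(t'/t)^{2\kappa}$.

In the second expression the coefficient of $z$ is
$\beta\theta_e-\Omega-t\beta\Omega'=\beta\theta_e$. The coefficient of $z^k$, $k\ge2$, is at most
$C^kt^{1-k}$ in absolute value.
\end{proof}

\begin{lemma}\label{char}
Let $u(z),e(z),\lambda(z)$ be germs with $t_*:=u(0)\ge t_1$, $e(0)\in I'$ and
$\lambda(0)\in[0,1]^2$. Suppose that for some radii $Z$ we have $\la e\ra\le t^{-1/2}$,
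$\la\lambda_i\ra\le t_1^{A-4}$ and
\begin{equation}\label{room}
\la u-\tau(y,x,e)\ra\le t'^\kappa-\kappa(1-t'/t_*)
\end{equation}
whenever $y\le x$ and $t':=t_*-\tau(y,x,e(0))\ge2$. If $t_0$ is large, then
$[f_\lambda(u,x,e)]\le C$.
\end{lemma}

\begin{proof}
Write the time and energy of the backward characteristic at position $y$ as
$u_y=u-\tau(y,x,e)+h_y$ and $e_y=e+d_y$. These are smooth germs in $z$, and
\[
d_y=-\int_y^xD_\lambda(u_{y'},y')\d y',\qquad
h_y=-\int_y^x\Big(\frac1{v(y',e+d_{y'})}-\frac1{v(y',e)}\Big)\d y'.
\]
Truncate all majorants at an arbitrary order, so that they are continuous in $y$. Suppose that
on $[y,x]$ we have $[h]\le\kappa(1-t'/t_*)$ and that $[d]$ is below a small fixed constant. This
holds for $y$ near $x$, since $[h_y]=O((x-y)^2)$. By \eqref{room},
\[
\la u_y\ra\le t'^\kappa-|h_y(0)|\le u_y(0)^\kappa .
\]
Hence \eqref{comp} and \eqref{Dt} give
\[
[D_\lambda(u_y,y)]\le C\max(t',t_0)^{-A}+Ct_1^{A-4}t'^{-A}\mathbf 1_{t'\ge t_1/4}
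\le o(1)\,t'^{-3}.
\]
Integrating, $[d_y]\le o(1)t'^{-2}$. Since $1/v$ is holomorphic in the energy,
\[
[h_y]\le C\int_y^x[d_{y'}]\d y'\le o(1)\Big(\frac1{t'}-\frac1{t_*}\Big)
\le o(1)\Big(1-\frac{t'}{t_*}\Big).
\]
This improves both assumptions, uniformly in the order of truncation. So the bounds hold for the
full series as long as $t'\ge2$.

Choose $y\in2\pi\mathbb Z$ with $2\le t'\le2+\max T$. Then
$f_\lambda(u,x,e)=\hat f(u_y,0,v(0,e_y))$, where $u_y(0)+\la u_y\ra\le C$ and $\la e_y\ra=o(1)$.
The majorant of $f^0$ is bounded there at every fixed radius, because $a<s$. Definition
\ref{close} and \eqref{comp} finish the proof.
\end{proof}

Take $u=t+z_1$, energy $e+z_1\beta$ and parameter $\lambda+(z_2,z_3)$. For $Z_1=t^\kappa$,
Lemma \ref{free} bounds the left side of \eqref{room} by $t'^\kappa(t'/t)^\kappa$, and
\eqref{room} follows by concavity. With \eqref{shift} we obtain
\begin{equation}\label{mom}
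[\rho_{\lambda+(z_2,z_3)}(t+z_1,x)]\big(t^\kappa,t_1^{A-4},t_1^{A-4}\big)\le C,
\qquad \|J\|_t\le C,
\end{equation}
where $J$ is the current of $f^D$.

\begin{lemma}\label{prof}
Let $g$ be the profile of $f_{00}$ for $u\ge t_1$, or of $f_{10}$ for $u\ge2t_1$, and let $F$ be
its mean. Then:
\begin{enumerate}
\item $|\partial^\nu g|\le Cr^{-|\nu|}|\nu|!^s$;
\item $\|F-F^0\|_{C^3}=o(1)$.
\end{enumerate}
Moreover, there is a continuous periodic $g_\infty$ such that $f^D-g_\infty(\varphi,e)\to0$
uniformly as time tends to infinity.
\end{lemma}

\begin{proof}
We have $g(\vartheta,e)=f_\lambda(-\vartheta/\Omega(e),0,e)$, and by periodicity we may assume
$-\vartheta/\Omega\in[3t_1,3t_1+\max T]$. Vary $\vartheta$ and $e$ with radii $(r,r)$. The left
side of \eqref{room} is at most $Ct_1r=o(1)$, so Lemma \ref{char} gives (1).

For the rest, follow characteristics forward from $y=0$ in the variables
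$\vartheta=\varphi(u,y,e)$ and $e$:
\[
\frac{{\rm d}\vartheta}{{\rm d}y}=(\theta_e-\Omega'u)D_\lambda(u,y),\qquad
\frac{{\rm d}e}{{\rm d}y}=D_\lambda(u,y),\qquad u=\frac{\theta(y,e)-\vartheta}{\Omega(e)}.
\]
Let $\vartheta$ range over a fixed interval of length $4\pi$ on which $-\vartheta/\Omega\ge3$.
Then $u$ is comparable to $1+y$. The $C^3$ norm of the vector field in $(\vartheta,e)$ is at most
$Cu^4\max(u,t_0)^{-A}$, whose integral over $y\geq0$ is $o(1)$. So the flow stays $o(1)$-close
to the identity in $C^3$, and converges as $y\to\infty$.

This flow transports the values of $\hat f$ at $y=0$. As a function of $(\vartheta,e)$, these are
$o(1)$-close in $C^4$ to the profile of $f^0$. This proves (2). For $\lambda=(1,1)$ it gives the
limit $g_\infty$, which is periodic because $(y,\vartheta)$ and $(y+2\pi,\vartheta+2\pi)$
describe the same point.
\end{proof}

For a function of $u$ near $t$, write $|h|_n=|\partial_u^nh(t)|\,t^{\kappa n}/n!^s$. We call $h$
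\emph{negligible} if for every $k$ we have $|h|_n\le C_kt^{-k}$, uniformly for $n\le t^{A+1}$ and
in the spatial variables.

We call $b(u,e)$ an \emph{amplitude} if
$|\partial_u^i\partial_e^kb(t,e)|\le C^{1+i+k}(i+k)!^st^{-i}$. We call $G(\vartheta,e)$
\emph{regular} if it is periodic, is supported in $e\in I'$, and satisfies
$|\partial^\nu G|\le C(C/r)^{|\nu|}|\nu|!^s$. Products and $e$-derivatives of amplitudes are
amplitudes, and so are $1/v$, $t/\varphi_e$, $\tau_e/\ell$ and $\ell/\tau_e$. If $G$ is regular,
so are $r\partial_eG$ and $r\partial_\vartheta G$. For $0<\ell=x-y\le Ct$ put
\[
\mathcal I_j(b,G)(u)=\int b(u,e)\,G(\varphi(u,x,e),e)\,(\partial_u^jD^+)(u-\tau(y,x,e),y)\d e.
\]

\begin{lemma}\label{osc}
Let $b$ be an amplitude and let $G$ be regular. Then:
\begin{enumerate}
\item $|\mathcal I_j(b,G)|_n\le C\exp(-n\ell/(Ct))\big((n+j)^st_1^{-\kappa}\big)^j$;
\item if $G$ has mean zero in $\vartheta$, then $\mathcal I_0(b,G)$ and
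$\int b\,G(\varphi,e)\d e$ are negligible.
\end{enumerate}
\end{lemma}

\begin{proof}
Use \eqref{shift}. Only energies with $t'=t-\tau\ge t_1$ contribute. For such an energy take
$Z=t^\kappa(t/t')^\kappa\le t^{2\kappa}$. By Lemma \ref{free} the arguments of $G$ have
$\la\cdot\ra\le Ct^{4\kappa-1}=o(r)$, and the time argument of $D^+$ has
$\la\cdot\ra\le t'^\kappa$. By \eqref{comp}, the majorant of the integrand, truncated at order
$n$, is at most
\[
C\sum_{k\le n}|\partial_u^{k+j}D^+(t',y)|\frac{t'^{\kappa k}}{k!^s}
\le C(n+j)^{sj}\,t'^{-\kappa j}\|D^+\|_{t'}.
\]
Passing from the radius $Z$ to $t^\kappa$ multiplies the term of order $n$ by
$(t'/t)^{\kappa n}\le\exp(-\kappa n\tau/t)$. This proves (1).

For (2), let $G_1$ be the primitive of $G$ in $\vartheta$ with mean zero, and let
$b_1=tb/\varphi_e$. Integration by parts in $e$ gives
\[
\mathcal I_j(b,G)=-\frac1t\mathcal I_j(\partial_eb_1,G_1)
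-\frac1{tr}\mathcal I_j(b_1,r\partial_eG_1)
+\frac\ell t\,\mathcal I_{j+1}(b_1\tau_e/\ell,G_1).
\]
Iterate $k$ times, apply (1), and use $(\ell/t)^j\exp(-n\ell/(Ct))\le C_j(n+1)^{-j}$. We get
\[
|\mathcal I_0(b,G)|_n\le C_k\max_{j\le k}\,(tr)^{j-k}\big((n+1)^{s-1}t_1^{-\kappa}\big)^j .
\]
For $n\le t^{A+1}$ we have $(n+1)^{s-1}\le2t^{\kappa/4}$ by \eqref{par}. So the right side is at
most $C_kt^{-\kappa k/2}$. Without the factor $D^+$ the same argument gives $C_k(tr)^{-k}$.
\end{proof}

\begin{theorem}\label{key}
Assume {\rm(H1)--(H4)}. For every $t_0$-close datum and every $D\in\mathcal X$ there is
$E^D_\infty(x)$ such that
\[
\|E[f^D]-E^D_\infty\|_t\le\big(\tfrac3{10}+o(1)\big)t^{-A}\qquad(t\ge t_0).
\]
For the reference solution, $\|E[f^0]-E^0_\infty\|_t\le o(1)t^{-A}$.
\end{theorem}

\begin{proof}
\emph{Step 1: high orders.} By \eqref{amp} and \eqref{mom},
\[
\sum_{n>t^{A+1}}|E[f^D]|_n\le2t^{\kappa-A-1}\|J\|_t=o(1)t^{-A}.
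\]
From now on $n\le t^{A+1}$.

\emph{Step 2: linearization in the recent field.} Write $\rho_{11}=\rho_{10}+\dot\rho+\mathcal R$,
where $\dot\rho=\partial_{\lambda_2}\rho_\lambda|_{\lambda=0}$ and
\[
\mathcal R=\int_0^1(1-\gamma)\,\partial_{\lambda_2}^2\rho_{1\gamma}\d\gamma
+\int_0^1\partial_{\lambda_1}\partial_{\lambda_2}\rho_{\gamma0}\d\gamma .
\]
By \eqref{mom} and $A\ge13$,
\[
\sum_{n\le t^{A+1}}|\mathcal R|_n\le Ct^{2(A+1)(s-1)}t_1^{-2(A-4)}
\le Ct^{\kappa/2+6-3A/2}=o(1)t^{-A}.
\]
By Lemmas \ref{prof} and \ref{osc}, the field of $\rho_{10}$ is a negligible term plus the static
field $\bar E_{t_1}(x)$ of the mean profile of $f_{10}$.

Let $g$ and $F$ be the profile and the mean profile of $f_{00}$. On the support of $D^+$ we have
$f_{00}=g(\varphi,e)$. So Duhamel's formula gives
\[
\dot\rho(u,x)=-\int_{-\infty}^x\!\int D^+(u-\tau,y)
\Big(\partial_eg+\big(\theta_e(y,e)-(u-\tau)\Omega'(e)\big)\partial_\vartheta g\Big)
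\frac{\d e\d y}{v(x,e)},
\]
with the derivatives of $g$ evaluated at $(\varphi(u,x,e),e)$. Only $\ell\le Ct$ contributes.
The contribution of $g-F$ is negligible by Lemma \ref{osc}(2), since the extra factors are powers
of $t$. The contribution of $F$ is \eqref{resp} with the field $D^+$ and $\psi=1$.

To estimate its derivative of order $n$, put $L_n=t^{9/10}/(n+1)$. We split it into a near part,
with $\psi(\sigma)=\chi(\sigma/L_n)$, and a far part, with $\psi(\sigma)=1-\chi(\sigma/L_n)$.

\emph{Step 3: the far part.} Here $\ell\ge L_n/C$, and $\psi(\tau)$ is an amplitude. Fix a large
integer $k$, and first let $n\ge k$. On $D^+(u-\tau,y)$ we have
$\partial_u=-\tau_e^{-1}\partial_e$. Use this $k$ times and integrate by parts. The $k$-th
derivative of the far density becomes an integral over $y$ of finitely many terms
$r^{-1}(\ell r)^{-k}\mathcal I_0(b,G)$. By Lemma \ref{osc}(1) at order $n-k$, the far density has
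\[
|\cdot|_n\le C_k\,t^{\kappa k}n^{-k}\cdot t\,r^{-1}(L_nr)^{-k}\le C_kt^{2-(1/10-\kappa)k}.
\]
For $n<k$ we use Lemma \ref{kernel} with $\|F\|_{C^{m+1}}\le C_mr^{-m-1}$. The far field then has
$|\cdot|_n\le C_{k,m}t^{\kappa k+2-m/10}$ for every $m\geq2$. Choosing $k$ and then $m$ large, the
sum of the far fields over $n\le t^{A+1}$ is $o(1)t^{-A}$.

\emph{Step 4: the near part.} Here $\sigma\le2L_n$. Therefore $D^+=\tilde D$ near time
$t-\sigma$, and $t^{\kappa n}\le(1+o(1))(t-\sigma)^{\kappa n}$. By Lemma \ref{kernel} and
\eqref{Dt}, the sum over $n$ of the near fields is at most
\begin{equation}\label{near}
(1+o(1))\,2\pi\int_0^{2t^{9/10}}\sup_{x,y}|K_F|\;\|\tilde D\|_{t-\sigma}\d\sigma
\le(3+o(1))N(V,F)\,t^{-A}.
\end{equation}
By (H4) and Lemma \ref{prof}(2), $N(V,F)<1/10$ for large $t_0$. Thus
\[
\|E[f^D]-\bar E_{t_1}\|_t\le\big(\tfrac3{10}+o(1)\big)t^{-A}.
\]

\emph{Step 5: the limit.} Compare the decompositions of $E[f^D](t)$, at order $n=0$, for two
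values $t_1,t_1'\in[t^{3/4},2t^{3/4}]$. Their mean profiles $F$ differ by $o(1)$ in $C^3$. Since
$K_F$ is linear in $F$, \eqref{near} shows that the near parts differ by $o(1)t^{-A}$. Hence
$\|\bar E_{t_1}-\bar E_{t_1'}\|_\infty\le o(1)t^{-A}$. Summing over the times $2^{4j/3}t$,
$j\ge0$, we see that $\bar E_{t_1}$ has a limit $E^D_\infty$ as $t_1\to\infty$, and that
$\|\bar E_{t_1}-E_\infty^D\|_\infty\le o(1)t^{-A}$. This proves the first assertion.

For $f^0$ we have $D=0$, so the near part vanishes.
\end{proof}

\section{Damping for the nonlinear equation}

Consider \eqref{VP} with the external field
\begin{equation}\label{H}
H=\Phi-E^0_\infty-\chi(t/t_0)\big(E[f^0]-E^0_\infty\big).
\end{equation}
It depends only on the reference solution and on $t_0$. It belongs to $G^a$, has mean zero, and
equals $H_\infty:=-U'-E^0_\infty$ for $t\ge2t_0$.

\begin{theorem}\label{damp}
Assume {\rm(H1)--(H4)}, let $\eta>0$, and let $t_0$ be sufficiently large. For every $B$ there is
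$\delta>0$ with the following property. If $f_{\rm in}$ is supported in $S$, has $G^a$ bound $B$
and satisfies $\|f_{\rm in}-f^0(0)\|_\infty\le\delta$, then for the solution of \eqref{VP},
\eqref{H}:
\begin{enumerate}
\item $\|f(t)-f^0(t)\|_{L^1}\le\eta$ for $0\le t\le1$;
\item on each characteristic that meets $\{v>0,\ v^2/2+U\in I\}$ at a time $t\ge1$, the velocity
stays positive and $v^2/2+U$ varies by at most $\eta$ on $[1,\infty)$;
\item there is $E_\infty(x)$ with $\|E[f](t)-E_\infty\|_\infty\le t^{-A}$ for $t\ge t_0$;
\item $f(t)$ converges weakly to a steady solution of \eqref{VP} with external field $H_\infty$.
\end{enumerate}
\end{theorem}

\begin{proof}
Choose $\delta$ by Remark \ref{delta}, small enough that (1) also holds by Lemma \ref{local}.
The set $\mathcal X$ is convex and contains $\chi(t/t_0)\hat D$. By the Arzel\`a--Ascoli theorem
and Fatou's lemma it is compact for locally uniform convergence. Define
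\[
\mathcal TD=H-\Phi+E[f^D].
\]
This map is continuous, by Gronwall's inequality for the characteristics.

We check that it preserves $\mathcal X$. For $t\le t_0$ we have $f^D=\hat f$, so
$\mathcal TD=\hat D$. For $t\ge t_0$,
\[
\mathcal TD-(E^D_\infty-E^0_\infty)=(E[f^D]-E^D_\infty)-\chi(t/t_0)(E[f^0]-E^0_\infty).
\]
By Theorem \ref{key} this has norm $\|\cdot\|_t\le(\frac3{10}+o(1))t^{-A}\le t^{-A}$. The field
$\mathcal TD$ is smooth in $t$ and has mean zero. Finally, the densities of $f^D$ and $f^0$ are
bounded independently of $L$, since their values and supports are. So $\mathcal TD$ is
$L$-Lipschitz if $L$ was chosen large.

By the Schauder--Tychonoff theorem, $\mathcal T$ has a fixed point $D$. Then $f^D$ solves
\eqref{VP}, and $f^D=f$ by uniqueness. Statement (2) follows from \eqref{Dt} and $V-U=o(1)$, and
(3) from Theorem \ref{key}. Since $\Omega'>0$, Lemma \ref{prof} and the Riemann--Lebesgue lemma
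show that $f(t)$ converges weakly to the mean of $g_\infty$. This limit is a function of
$v^2/2+V$ on $v>0$, its field is $E_\infty=E^D_\infty$, and $-V'=H_\infty+E_\infty$. This
proves (4).
\end{proof}

\section{Averaging and stabilization}

Let $R\ge1$, and put
\[
\Lambda=2000R^2,\qquad \alpha=\frac1{5\Lambda}.
\]
Let $a_0(R,A)$ be the corresponding number $s$ in \eqref{par}, and let $1<a<a_0(R,A)$. We assume:
\begin{enumerate}
\item[\textbf{(E)}] $\mu\in G^a(\R)$ is nonnegative, is supported in $[-R,R]$, and
$\|\mu\|_{C^3}\le R$.
\end{enumerate}
We work in the frame of the wave, in which the equilibrium is $\mu_c(v)=\mu(v-c)$, with $c$ large.

Take $\zeta\in G^a$ supported in $[-1,1]$, with $0\le\zeta\le1$ and $\zeta=1$ near $0$. For small
$d>0$ and $\gamma\in(0,1)$ define on $\T$
\[
q(x)=\gamma\big(\zeta(x/d-3)-\zeta(x/d)\big).
\]
Then $\int q=0$ and $|q|<1$. The mean of $(1+q)^{-3}$ is continuous in $\gamma$, equals $1$ at
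$\gamma=0$, and tends to infinity as $\gamma\to1$. Choose $\gamma$ so that it equals $\Lambda$.
By H\"older's inequality,
\begin{equation}\label{hol}
\int_{\operatorname{supp}q}(1+q)^{-1}\d x\le(2\pi\Lambda)^{1/3}(4d)^{2/3}.
\end{equation}
Define
\[
w(t,x)=1+(1-\chi(2t))q(x),\qquad M(t)=\frac1{2\pi}\int_\T\frac{\d x}{w},\qquad M_1=M(1).
\]
Jensen's inequality gives $M\ge1$. By \eqref{hol}, $M\to1$ uniformly as $d\to0$, and we take $d$
so small that $M^6\le2$. Finally put
\begin{gather*}
\Phi=cw_t+c^2ww_x,\qquad U=-\tfrac12c^2(1+q)^2,\\
S=\T\times[c-R,c+R],\qquad I=[-c(R+1),c(R+1)].
\end{gather*}
Let $f^0$ solve \eqref{lin} with datum $\mu_c$, and let
\[
f_*(x,v)=\mu\big(M_1(v^2/2+U(x))/c\big)\mathbf 1_{v>0}.
\]

\begin{lemma}\label{aver}
Let $\varepsilon>0$. If $d$ is small and then $c$ is large, the following statements hold:
\begin{enumerate}
\item $\|f^0(t)-\mu_c\|_{L^1}\le\varepsilon/2$ for $0\le t\le1$, and
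$\|f^0(1)-f_*\|_{L^1}+\|f_*-\mu_c\|_{L^1}\le\varepsilon/2$;
\item conditions {\rm(H1)--(H4)} are satisfied;
\item they are also satisfied with $\Phi=-U'$ for all $t\geq0$, reference solution $f_*$, and
$S=S_*:=\{v>0,\ |v^2/2+U|\le c(R+\frac12)\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\Theta(t,x)=M^{-1}\int_0^xw^{-1}$, and introduce the area-preserving coordinates
\[
\xi=\Theta(t,x)-c\int_0^tM^{-1},\qquad P=Mw\,(v-cw).
\]
Along characteristics, $\frac{{\rm d}}{{\rm d}t}(v-cw)=-cw_x(v-cw)$. It follows that
\[
\dot\xi=\Theta_t+\Theta_x^2P,\qquad \dot P=-\frac{\Theta_{tx}}{\Theta_x}P-\Theta_{xx}P^2 .
\]
This is the Hamiltonian system of $h=\Theta_tP+\frac12\Theta_x^2P^2$. As a function of
$(t,\Theta,P)$, $h$ is smooth, periodic in $\Theta$ and independent of $c$. The parameter $c$
enters only through $\Theta=\xi+c\int_0^tM^{-1}$. The average of $h$ over the fast phase does not
depend on $\xi$, so the averaged system has $\dot P=0$.

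We use the first Bogolyubov theorem \cite{BM}: for a smooth vector field which is periodic in one
fast phase of nonvanishing frequency, solutions converge to those of the averaged field,
uniformly for compact sets of data and on any compact time interval where the averaged solutions
exist. Here, in addition, all derivatives of the vector field in $(\xi,P)$ are locally bounded
independently of $c$. Hence so are those of the flow and of its inverse. By interpolation,
\begin{equation}\label{conv}
f^0(t)\to\mu(P)\quad\text{in }C^k_{\xi,P}\text{ for every }k,\text{ uniformly for }t\in[0,1],
\end{equation}
as $c\to\infty$. Particles starting in $S$ keep $|P|\le R+o(1)$.

At $t=1$ the rescaled energy $p=e/c$ equals $P/M_1+P^2/(2cM_1^2w^2)$. Also
$\min I>\max U$ for large $c$. This gives (H2), and (H1) is clear.

Since $w=1$ off the support of $q$,
\[
\|\mu(P)-\mu_c\|_{L^1}\le2\pi\|\mu(M\cdot)-\mu\|_{L^1(\R)}
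+\|\mu\|_{L^1(\R)}\int_{\operatorname{supp}q}(1+w^{-1})\d x .
\]
By \eqref{hol} this is at most $\varepsilon/4$ for small $d$, for all $t$ and $c$. Fix such a $d$.
Then (1) follows for large $c$ from \eqref{conv} and the formula for $p$.

For $t\ge1$ we have $v=\sqrt{c^2w^2+2cp}$ with $w=1+q$. Hence, uniformly for bounded complex $p$,
\[
T=\frac{2\pi}c\Big(M_1-\frac{\Lambda p}c+O(c^{-2})\Big),\quad
\Omega=\frac c{M_1}+\frac{\Lambda p}{M_1^2}+O(c^{-1}),\quad
\theta_x=\frac1{M_1w}+O(c^{-1}).
\]
It follows that $T/(|T_e|v^2)\to M_1/(\Lambda w^2)\ge1/(4\Lambda)$, which gives (H3).

Condition \eqref{sig} and the number $N$ do not change when $p$ is used in place of $e$. Take
$\sigma_*=1/\Lambda$. Then \eqref{sig} holds for large $c$, and $\Psi_p\to\Lambda/M_1^2$ with all
derivatives in $p$, uniformly for $\sigma\ge\sigma_*$. By \eqref{conv}, the mean profile
$F^0=\frac1{2\pi}\int_\T f^0(1)\,\theta_x\d x$ tends to $\mu(M_1p)$ in $C^3$ as a function of $p$.
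Therefore
\[
N(U,F^0)\to\frac{2\pi}\Lambda\big(\|\mu'\|_{L^1}+2\pi M_1^6\|\mu'''\|_{L^1}\big)
\le\frac{2\pi(2+8\pi)R^2}{\Lambda}<\frac1{10}.
\]
This proves (2). The mean profile of $f_*$ is exactly $\mu(M_1p)$, so the same computation
proves (3).
\end{proof}

\begin{theorem}\label{main}
Let $\iota=\pm1$, $R\ge1$, let $A\ge13$ be an integer, and let $1<a<a_0(R,A)$. Suppose that $\mu$
satisfies {\rm(E)}, and let $\varepsilon>0$. Then there exist $c,t_*>0$ and a bounded field
$H\in G^a([0,\infty)\times\T)$ of mean zero, with
\[
H(t,x)=H_\infty(x+ct)\qquad(t\ge t_*),
\]
which have the following property. For every $B$ there is $\delta>0$ such that, if $f_{\rm in}$
is supported in $\T\times[-R,R]$, has $G^a$ bound $B$ and satisfies
$\|f_{\rm in}-\mu\|_\infty\le\delta$, then for the solution of \eqref{VP}:
\begin{enumerate}
\item $\|f(t)-\mu\|_{L^1}\le\varepsilon$ and $\|E[f](t)\|_\infty\le\varepsilon$ for all $t\ge0$;
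\item there is $E_\infty$ such that $|E[f](t,x)-E_\infty(x+ct)|\le t^{-A}$ for all $x$ and
$t\ge t_*$;
\item $f(t,x-ct,v)$ converges weakly to a function $f_\infty(x,v)$ as $t\to\infty$, and
$f_\infty(x+ct,v)$ solves \eqref{VP} with external field $H_\infty(x+ct)$.
\end{enumerate}
\end{theorem}

\begin{proof}
Choose $d$ and $c$ by Lemma \ref{aver}. The change of variables $(x,v)\mapsto(x+ct,v+c)$ preserves
the form of \eqref{VP} and takes $\mu$ to $\mu_c$. In the new variables take the field \eqref{H},
and apply Theorem \ref{damp} with a small $\eta$. This gives (2) and (3) with $t_*=2t_0$.

For $t\le1$ we have $\|f(t)-\mu_c\|_{L^1}\le\varepsilon/2+\eta$. For $t\ge1$ let $Y_t$ be the
characteristic flow of $f$ from time $1$ to time $t$. It preserves area. The function $f_*$ is a
Lipschitz function of $v^2/2+U$ on $v>0$. So Theorem \ref{damp}(2) gives
$\|f_*-f_*\circ Y_t\|_{L^1}\le C\eta$, with $C$ independent of $\eta$ and $t$. Hence
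\begin{equation}\label{L1}
\|f(t)-f_*\|_{L^1}=\|f(1)-f_*\circ Y_t\|_{L^1}\le\|f^0(1)-f_*\|_{L^1}+(C+1)\eta .
\end{equation}
By Lemma \ref{aver}(1), $\|f(t)-\mu_c\|_{L^1}\le\varepsilon$ for all $t$ if $\eta$ is small. The
bound on the field follows because $E[\mu_c]=0$. The numbers $d,c,\eta,t_0$ were chosen
independently of $B$ and $f_{\rm in}$, and therefore so was $H$.
\end{proof}

\begin{coro}\label{periodic}
Under the conditions of Theorem \ref{main}, there is a smooth time-periodic field $H_*(x+ct)$ for
which \eqref{VP} has a travelling wave solution $f_{\rm per}$ with the following properties:
\begin{enumerate}
\item $\|f_{\rm per}(t)-\mu\|_{L^1}\le\varepsilon$ for all $t\in\R$;
\item for all $B,\varepsilon'>0$ there is $\delta>0$ such that every datum with $G^a$ bound $B$,
supported in a fixed neighborhood of $\operatorname{supp}f_{\rm per}(0)$ and uniformly
$\delta$-close to $f_{\rm per}(0)$, gives a solution with
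$\sup_{t\ge0}\|f(t)-f_{\rm per}(t)\|_{L^1}\le\varepsilon'$. This solution satisfies {\rm(2)} and
{\rm(3)} of Theorem \ref{main}, with $H_\infty=H_*$ and some $t_*$.
\end{enumerate}
\end{coro}

\begin{proof}
Take $f_{\rm per}(t,x,v)=f_*(x+ct,v+c)$ and use Lemma \ref{aver}. For the steady reference
solution $f_*$, the field \eqref{H} is $H_*=-U'-E[f_*]$, whatever $t_0$ is. So Theorem \ref{damp}
and \eqref{L1} apply to this one field with $\eta$ arbitrarily small.
\end{proof}

\begin{remark}
(i) By the Denjoy--Carleman theorem there are cutoff functions that belong to $G^a$ for every
$a>1$. The product of such a cutoff with any nonnegative analytic profile satisfies (E) for some
$R$. Thus Theorem \ref{main} covers truncated two-stream and bump-on-tail equilibria of any
density and any beam separation. Other spatial periods reduce to $2\pi$ by scaling.

(ii) The field is large and depends on $\varepsilon$. At each moment a small fraction of the
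particles is crossing the barrier at high speed, so we do not claim closeness to $\mu$ in kinetic
energy. The index $a_0$ is very close to $1$, and we give no explicit value of $\delta$.

(iii) The proof uses that all particles pass the barrier. It does not treat equilibria with
unbounded velocity support, or higher space dimensions.
\end{remark}

\end{document}
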